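# Bounded push-forwards under singular morphisms over local fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aizenbud, Gourevitch, Kazhdan and Sayag bounded the push-forward of a smooth measure under a smooth morphism, uniformly over the fields $\mathbb F_{\ell^e}((t))$. We extend their bound to flat morphisms whose fibres have rational or F-rational singularities. Our bound is polynomial in the radius, and the density is Hölder continuous. This proves their conjecture that the Aizenbud–Avni theorem holds in positive characteristic, and their conjecture on the Chevalley map. We also characterise the morphisms whose densities lie in every $L^r$. There is no restriction on the characteristic, and no general resolution theorem is used.

## 1. Introduction

### 1.1. Previous results

In [1], a smooth variety $X/\mathbb F_\ell$ with a "$\mu$-rectification" is given measures $\mu_m^{X,e}$, supported on balls of radius $\ell^{em}$ in $X(\mathbb F_{\ell^e}((t)))$. For a **smooth** morphism $\gamma:X\to Y$, the push-forward theorems [1, §§1.2.5–1.2.6] give, for each $m$, an unspecified $m'$ with
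$$\gamma_*\mu_m^{X,e}\le \ell^{em'}\mu_{m'}^{Y,e}\qquad\text{for all }e.\tag{1}$$
They also show that the density is locally constant, uniformly in $e$.

For singular morphisms, the best results I know are the following.

* In characteristic zero, flat morphisms whose fibres have rational singularities give continuous densities [6]. The bounds are uniform in large residue characteristic [7]. Densities lying in every $L^r$ are characterised by jet-flatness [8].
* In characteristic $p$, generically smooth morphisms give $L^{1+\epsilon}$ densities [3, Appendix A], and analytic log canonical thresholds are positive [9].
* The bounded-density analogue of [6] in characteristic $p$ is conjectured in [2, §1.3.1] ("geo-FRS implies an-FRS"). So is its special case, the Chevalley map of $\mathfrak{gl}_n$.
* For the Chevalley map of $\mathfrak{gl}_n$, boundedness is known when $p>n/2$ [2]. The weaker property of lying in every $L^r$, $r<\infty$, is obtained for $\mathfrak{gl}_n$ in [4], and for unitary groups with $p$ odd in [5].

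### 1.2. Setting

Let $k$ be $\mathbb F_\ell$ or $\mathbb F_\ell((t))$, of characteristic $p$. Let $\Bbbk$ be an algebraic closure of $\mathbb F_\ell((t))$. The letter $F$ denotes any finite extension of $\mathbb F_\ell((t))$, with residue field of size $q$ and normalised absolute value. A *scale* for $F$ is a real number $H\ge1$. If $k=\mathbb F_\ell((t))$, we also require $H\ge |t|_F^{-1}$.

Let $X,Y$ be smooth closed subvarieties of affine spaces over $k$, of pure dimensions $n+d$ and $d$, with nowhere vanishing top forms $\omega_X,\omega_Y$. Let $\gamma:X\to Y$ be smooth on a dense open set. Its Jacobian ideal is $\mathfrak j=\mathrm{Fitt}_n\Omega_{X/Y}$.

Write $\|\cdot\|$ for the maximum norm and $B(H)=\{x\in X(F):\|x\|\le H\}$. For an ideal $\mathfrak a$, let $|\mathfrak a(x)|$ be the maximum of the absolute values of a fixed finite set of generators. A function $\psi$ is *$H$-smooth* if it vanishes for $\|x\|>H$ and $\psi(x)=\psi(x')$ whenever $\|x-x'\|<1/H$.

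Let $\omega_y=\omega_X/\gamma^*\omega_Y$ be the Gelfand–Leray form on $X_y\setminus V(\mathfrak j)$. All fibre integrals are taken over this smooth part. Since $V(\mathfrak j)(F)$ has measure zero,
$$\gamma_*(\psi|\omega_X|)=\rho_\psi|\omega_Y|,\qquad \rho_\psi(y):=\int_{X_y(F)}\psi\,|\omega_y|.$$
Write $\rho_H$ when $\psi=1_{B(H)}$.

Constants $a,C$ may grow from line to line. **They never depend on $F$, $H$ or $y$.**

### 1.3. New results

**Theorem A.** *Suppose that $\gamma$ is flat and that one of the following holds.*

* **(R)** *Every fibre $X_y$, $y\in Y(\Bbbk)$, is normal and admits a proper birational morphism $\eta:\widetilde Z\to X_y$ with $\widetilde Z$ smooth and $\eta^*\omega_y$ regular.*
* **(F)** *Every fibre $X_y$, $y\in Y(\Bbbk)$, is F-rational in the sense of tight closure theory.*

*Then there are $a,C,\kappa>0$ such that for every $F$, every scale $H$, every $H$-smooth $\psi$ with $|\psi|\le1$, and all $y,y'\in Y(F)$,*
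$$|\rho_\psi(y)|\le CH^a,\qquad |\rho_\psi(y)-\rho_\psi(y')|\le CH^a\|y-y'\|^\kappa .$$

Condition (R) is the geo-FRS condition of [2]. Both conditions are local, and smooth morphisms satisfy both.

**Corollary 1.** *Let $\gamma$ be a flat morphism of $\mu$-rectified varieties over $\mathbb F_\ell$ satisfying (R) or (F). There are integers $a,C$ such that*
$$\gamma_*\mu_m^{X,e}\le C\,\ell^{eam}\,\mu_{am}^{Y,e}\qquad(m\ge0,\ e\ge1).$$
*In particular (1) holds for these morphisms, with $m'$ linear in $m$.*

**Corollary 2.** *Both conjectures of [2, §1.3.1] hold. Moreover, over any local field of positive characteristic, the following maps send smooth compactly supported measures to measures with bounded, Hölder continuous density:*

* *the Chevalley maps of $\mathfrak{gl}_n$ and of unitary Lie algebras;*
* *the map $G\to G/\!/G$, for every connected reductive $G$ with simply connected derived group.*

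These results come from an exact criterion. Let $\mathcal L_mZ$ be the jet scheme whose points are $Z(\Bbbk[\pi]/\pi^m)$. For a prime divisor $E$ over $X_\Bbbk$, let $A(E)=1+\operatorname{ord}_E\omega_X$ be its log discrepancy. Put $\operatorname{lct}(\mathfrak a)=\inf_E A(E)/\operatorname{ord}_E\mathfrak a$.

**Theorem B.** *Let $\mathfrak a\subset\mathcal O(X)$ be an ideal that is nonzero on every component, and let $\delta\ge0$. The following are equivalent.*

1. *For all $y\in Y(\Bbbk)$ and all $E$, we have $A(E)\ge d\operatorname{ord}_E(\mathfrak m_y\mathcal O_X)+\delta\operatorname{ord}_E\mathfrak a$. (The first term is omitted if $d=0$.)*
2. *For all $y\in Y(\Bbbk)$, $m\ge1$ and $0\le j\le m$,*
$$\dim\{x\in\mathcal L_mX_y:\operatorname{ord}_x\mathfrak a\ge j\}\le mn-\delta j.\tag{2}$$
3. *For each $\epsilon>0$ there are $a,C$ such that for all $F$, $H$, $y\in Y(F)$ and $0<\sigma\le1$,*
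$$\int_{X_y(F)\cap B(H)\cap\{|\mathfrak j|\ge\sigma,\ |\mathfrak a|\ge\sigma\}}|\mathfrak a|^{-\delta}|\omega_y|\le CH^a\sigma^{-\epsilon}.$$

**Theorem C.**

(a) *If $0\le s<\operatorname{lct}(\mathfrak a)$, then $\int_{B(H)}|\mathfrak a|^{-s}|\omega_X|\le CH^a$. If $s>\operatorname{lct}(\mathfrak a)$, the integral diverges for some $F$ and $H$.*

(b) *We have $\rho_H\in L^r(|\omega_Y|)$ for all $F$, $H$ and $1\le r<\infty$ if and only if $\dim\mathcal L_mX_y\le mn$ for all $m$ and all $y\in Y(\Bbbk)$. In that case $\|\rho_H\|_r\le C_rH^{a_r}$.*

The map $(x_1,x_2)\mapsto x_1x_2$ has a logarithmically unbounded density, so $r=\infty$ cannot be included in (b). Our constants come from a compactness argument and are not explicit.

### 1.4. Method and credits

We dominate $|\omega_y|$ by finitely many forms $|d\log g_1\wedge\dots\wedge d\log g_n|$, whose integrals are bounded by Bézout's theorem. The functions $g_i$ are found at one valuation at a time, by nearly minimising $|\omega_y/d\log g|$. Frobenius shows that a near-minimiser gives coordinates on a large polydisc, and the jet condition limits the size of such polydiscs.

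The infimum in question is a version of Temkin's Kähler seminorm [14]. The compact space of valuations is Berkovich's, used in the spirit of [15]. The rescaling of jets in Lemma 3.1 is Mustață's device. Lemma 6.1 adapts the inversion of adjunction argument of Ein and Mustață [12]; see [13] for characteristic $p$. The bookkeeping with powers of $H$ follows Kottwitz [23, §18].

## 2. Preliminaries

### 2.1. Standard families

Each $c\in k^\times$ satisfies $H^{-a}\le|c|\le H^a$ for some $a=a(c)$. So on $B(H)$ a regular function is bounded by $H^a$ and is $H^a$-Lipschitz. If functions $u_i$ generate the unit ideal, then $\max|u_i|\ge H^{-a}$ on $B(H)$. In particular, for a unit $u$, the function $|u|1_{B(H)}$ is $H^a$-smooth.

A *standard family* over an affine variety $S$ is a scheme
$$Z=\{f_1=\dots=f_c=0\}\subset S\times\mathbb A^N,\qquad N=n+c.$$
Let $J$ be the maximum of the absolute values of the $c\times c$ minors of $\partial f/\partial x$. For an $n$-tuple $g$ of polynomials in $x$, put
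$$\{g\}=\det\frac{\partial(g_1,\dots,g_n,f_1,\dots,f_c)}{\partial(x_1,\dots,x_N)}.$$
Where $J\neq0$, the fibre $Z_s$ carries the form $\omega_s$ defined by $dg_1\wedge\dots\wedge dg_n=\{g\}\omega_s$. We abbreviate $d\log g=\bigwedge_i dg_i/g_i$.

The graph of $\gamma$ is a smooth subvariety of the product of $Y$ with an affine space, so it is locally a complete intersection. Hence there are $u_i$ generating the unit ideal of $\mathcal O(X)$ such that each $X_{u_i}$, with $1/u_i$ as an extra coordinate, is a standard family over $Y$. On this chart the minors generate $\mathfrak j$, and the two fibre forms differ by a unit.

Partition $B(H)$ according to the first $i$ with $|u_i|\ge H^{-a}$. The indicator of the $i$-th piece is $H^{a'}$-smooth on the $i$-th chart. On that piece, $|\mathfrak j|\ge\sigma$ implies $J\ge\sigma H^{-a'}$. It therefore suffices to prove our fibre estimates for standard families, at the cost of powers of $H$.

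### 2.2. Two known facts

Let $V$ be a smooth variety over $\Bbbk$.

**Fact 2.1** (Zhu [10, Theorem A], extending [11]). *An irreducible closed cylinder $W$ in the arc space of $V$ that does not dominate a component of $V$ defines a valuation $\operatorname{ord}_W=e\operatorname{ord}_E$, for some divisor $E$ over $V$ and integer $e\ge 1$. Moreover $\operatorname{codim}W\ge eA(E)$.*

From now on $Q$ denotes a power of $p$, and $\mathfrak m^{[Q]}$ is the ideal generated by the $Q$-th powers of elements of $\mathfrak m$.

**Fact 2.2** (cf. [16]). *If $x\in V(\Bbbk)$ and $G\in\mathcal O_{V,x}\setminus\mathfrak m_x^{[Q]}$, then $\operatorname{ord}_EG\le(Q-1)A(E)$ for every $E$ whose centre contains $x$.*

*Proof.* Let $\omega$ generate the canonical sheaf at $x$, and let $\mathcal C$ be the iterate of the Cartier operator corresponding to $Q$. The hypothesis gives $h\in\mathcal O_{V,x}$ with $\mathcal C(hG\omega)=\omega$. Every rational top form $\omega'$ satisfies $1+\operatorname{ord}_E\mathcal C\omega'\ge(1+\operatorname{ord}_E\omega')/Q$. Hence $A(E)\ge(\operatorname{ord}_EG+A(E))/Q$. ∎

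In étale coordinates, $G\notin\mathfrak m_x^{[Q]}$ means that some Hasse derivative $\partial^{(\alpha)}G$ with all $\alpha_i<Q$ is nonzero at $x$. This condition is open in $x$. So if an ideal $\mathfrak b$ is nonzero on every component, a single $Q$ satisfies $\mathfrak b\not\subset\mathfrak m_x^{[Q]}$ for all $x$. Then
$$\operatorname{lct}(\mathfrak b)\ge 1/(Q-1)>0.\tag{3}$$

## 3. From jets to logarithmic coordinates

Fix a standard family $Z\to S$ over $k$ and an ideal $\mathfrak a=(b_1,\dots,b_l)$. Assume that (2) holds for all fibres $Z_s$, $s\in S(\Bbbk)$. Choose a finitely generated subring $R\subset k$ containing the coefficients of the $f_i$, the $b_i$ and the equations of $S$. Put $k_0=\operatorname{Frac}R$.

In this section $\Lambda\supset k_0$ is an algebraically closed field with a nontrivial non-archimedean absolute value that is **trivial on $k_0$**. Its valuation ring is $\Lambda^\circ$.

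**Lemma 3.1.** *Let $s\in S(\Lambda^\circ)$, $\Phi\in\Lambda^\circ[u_1,\dots,u_N]^N$, and $\varpi,b\in\Lambda^\circ$ with $0<|\varpi|<|b|$. Suppose that, coefficientwise,*
$$f_i(s,\Phi)\equiv0\pmod\varpi,\qquad b_i(s,\Phi)\equiv0\pmod b\qquad\text{for all }i.$$
*Then $|\det\Phi'(0)|\le|\varpi|^c|b|^\delta$.*

*Proof.* Suppose not. Decreasing $\delta$ slightly if it is irrational, we may assume it is rational. The hypotheses and the failure of the conclusion then form a quantifier-free condition, in the language of valued fields over $k_0$, on $s,\varpi,b$ and the coefficients of $\Phi$.

Algebraically closed nontrivially valued fields admit quantifier elimination [19]. So this condition has a solution in the algebraic closure of $\Bbbk((\pi))$, hence in a finite extension. That extension is again a Laurent series field over $\Bbbk$. We may thus assume that all the data lie over $\Bbbk[[\pi]]$. Put $m=\operatorname{ord}\varpi$, $j=\operatorname{ord}b$ and $e=\operatorname{ord}\det\Phi'(0)$. Then $e<cm+\delta j$.

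Consider the closed set
$$W_s=\{x\in(\Bbbk[\pi]/\pi^m)^N: f_i(s,x)=0,\ b_i(s,x)\equiv0\bmod\pi^j\text{ for all }i\}\subset\mathbb A^{Nm}.$$
Let $W$ be a component of $W_s$. The closure of $\{(\lambda,x(\lambda\pi)):\lambda\ne0,\ x\in W\}$ is irreducible of dimension $\dim W+1$. Its fibre over $\lambda=0$ is nonempty and lies in $W_{s(0)}$. Hence $\dim W\le\dim W_{s(0)}\le mn-\delta j$. That is, $\operatorname{codim}W_s\ge cm+\delta j$.

On the other hand, $\Phi$ induces a morphism $\mathbb A^{Nm}\to\mathbb A^{Nm}$ with image in $W_s$. Its differential at $0$ is $\Phi'(0)$ acting on $(\Bbbk[\pi]/\pi^m)^N$. By the Smith normal form, the kernel has dimension at most $e$. Thus $\operatorname{codim}W_s\le e$, a contradiction. ∎

The next lemma replaces resolution of singularities.

**Lemma 3.2.** *Let $L$ be a perfect field of characteristic $p$. Let $K/L$ be finitely generated of transcendence degree $n$, with a non-archimedean absolute value. Suppose that $g\in(K^\times)^n$ has $d\log g\ne0$ in $\Omega^n_{K/L}$, and that for some $\theta\ge1$,*
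$$|d\log g'/d\log g|\le\theta\qquad\text{for all }g'\in(K^\times)^n.$$
*Then there is an $L$-algebra homomorphism $\tau:K\to K[[u_1,\dots,u_n]]$, written $\tau(h)=\sum_\alpha\tau_\alpha(h)u^\alpha$, such that*
$$\tau_0(h)=h,\qquad \tau(g_i)=g_i(1+u_i),\qquad|\tau_\alpha(h)|\le\theta^{np|\alpha|}|h|.$$

*Proof.* The $g_i$ form a separating transcendence basis. The first two requirements define $\tau$ on $L(g)$, and Hensel's lemma extends it to $K$. Since $L$ is perfect,
$$K=\bigoplus_{\beta\in[0,p)^n}g^\beta K^p.$$

Let $\partial_i=g_i\,\partial/\partial g_i$. Replacing $g_i$ by $h$ multiplies $d\log g$ by $\partial_ih/h$. So the hypothesis gives $|\partial_ih|\le\theta|h|$ for all $h\in K$. The projection onto $g^\beta K^p$ is
$$\prod_i\bigl(1-(\partial_i-\beta_i)^{p-1}\bigr),$$
so it has operator norm at most $\theta^{n(p-1)}$.

We claim that for every $Q$ there is an expansion
$$h=\sum_{\beta\in[0,Q)^n}g^\beta h_\beta^Q,\qquad|g^\beta h_\beta^Q|\le\theta^{n(Q-1)}|h|.$$
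We have just proved this for $Q=p$. To pass from $Q$ to $pQ$, apply the case $Q=p$ to each $h_\beta$. The exponent of $\theta$ becomes $n(Q-1)+n(p-1)Q=n(pQ-1)$, which proves the claim.

Applying $\tau$ gives
$$\tau(h)\equiv\sum_\beta g^\beta h_\beta^Q(1+u)^\beta\pmod{(u_1^Q,\dots,u_n^Q)}.$$
For $\alpha\ne0$, take the least $Q>\max_i\alpha_i$. Then $Q\le p|\alpha|$, and the bound follows. ∎

**Proposition 3.3.** *Let $z=(s,\xi)\in Z(\Lambda^\circ)$ satisfy $0<\min(J(z),|\mathfrak a(z)|)<1$. Let $L$ be the perfect closure of $k_0(s)$ in $\Lambda$. For every $\nu'>|\mathfrak a(z)|^\delta$ there is $g\in L[x]^n$ with*
$$0<|g_1(\xi)\cdots g_n(\xi)|<\nu'\,|\{g\}(z)|.$$

*Proof.* Put $K=L(\xi)$, and let $\mathfrak p\subset L[x]$ be the ideal of $\xi$. Since $L$ is perfect, the differentials at $\xi$ of elements of $\mathfrak p$ span a space of dimension $N-\operatorname{trdeg}(K/L)$. This space contains the independent vectors $df_1,\dots,df_c$. So $\operatorname{trdeg}(K/L)\le n$.

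*Case 1: $\operatorname{trdeg}(K/L)<n$.* There are $h\in\mathfrak p$ and coordinate functions $g_2,\dots,g_n$ with $\{h,g_2,\dots,g_n\}(z)\ne0$. Adding $1$ where necessary, assume $g_i(\xi)\ne0$ for $i\ge2$. By hypothesis some $w\in L[x]$ has $0<|w(\xi)|<1$. Put $g_1=h+w^{pM}$. Then $\{g\}$ does not depend on $M$, while $g_1(\xi)$ is nonzero and tends to $0$. Take $M$ large.

*Case 2: $\operatorname{trdeg}(K/L)=n$.* The form $\omega_s$ defines a nonzero $\omega\in\Omega^n_{K/L}$. Put
$$\nu=\inf\{|\omega/d\log g|:\ g\in(K^\times)^n,\ d\log g\ne0\}.$$
Multiplying $g_i$ by a $p$-th power does not change $d\log g$. So the infimum may be taken over polynomials, for which $\omega/d\log g=g_1\cdots g_n/\{g\}$. It suffices to prove $\nu\le|\mathfrak a(z)|^\delta$, and we may assume $\nu>0$.

Fix $\theta>1$ and choose $g$ with $|\omega/d\log g|\le\theta\nu$. Then Lemma 3.2 applies. Take $\lambda\in\Lambda$ with $0<|\lambda|<\theta^{-np}$. For each $h\in K$, the series $\tau(h)(\lambda u)$ has coefficients tending to $0$, and its Gauss norm is $|h|$.

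Put $\varphi(u)=\tau(\xi)(\lambda u)\in\Lambda^\circ[[u]]^N$. For every $P\in L[x]$, the Gauss norm of $P(\varphi)$ is $|P(\xi)|$. In particular $f(s,\varphi)=0$.

We now thicken $\varphi$ to dimension $N$. Split the variables as $x=(x',x'')$ so that $\Delta=\det(\partial f/\partial x'')$ has a value $\Delta_0\ne0$ at $z$. Let $b$ be a value $b_i(z)$ of largest absolute value, and choose $\varpi$ with $0<|\varpi|<|\Delta_0^2b|$. Let $M(u)$ be the adjugate of $(\partial f/\partial x'')(s,\varphi(u))$. With $c$ new variables $w$, set
$$\Phi(u,w)=\varphi(u)+\bigl(0,\ \varpi\Delta_0^{-1}M(u)w\bigr).$$
Taylor's formula gives
$$f(s,\Phi)\equiv\varpi\Delta_0^{-1}\Delta(s,\varphi)\,w\pmod{\varpi^2\Delta_0^{-2}},\qquad b_i(s,\Phi)\equiv b_i(s,\varphi)\pmod{\varpi\Delta_0^{-1}}.$$
Thus $f(s,\Phi)\equiv0\bmod\varpi$ and $b_i(s,\Phi)\equiv0\bmod b$.

The matrix $\Phi'(0)$ is block triangular, and $dx'_1\wedge\dots\wedge dx'_n=\pm\Delta_0\omega$. Hence
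$$\det\Phi'(0)=\pm\lambda^n\frac{\Delta_0\,\omega}{d\log g}\cdot(\varpi/\Delta_0)^c\Delta_0^{c-1}=\pm\lambda^n\varpi^c\frac{\omega}{d\log g}.$$

Delete from $\Phi$ all terms of degree at least $2$ whose coefficients lie in $\varpi\Lambda^\circ$. The result is a polynomial map satisfying the same congruences, with the same derivative at $0$. Lemma 3.1 gives $|\lambda|^n\nu\le|b|^\delta$. The value group of $\Lambda$ is dense, so we may let $|\lambda|\to\theta^{-np}$ and then $\theta\to1$. ∎

## 4. Proof of Theorem B

### 4.1. Integrals of logarithmic forms

The functions found above may have inseparable coefficients. The next lemma shows that this costs only a constant.

**Lemma 4.1.** *Let $s\in S(F)$ and $g\in F^{1/Q}[x]^n$. Suppose that all $f_i,g_i$ have degree at most $D$ in $x$, where $D\ge1$. For $U\ge1$,*
$$\int_{Z_s(F)\cap\{U^{-1}\le|g_i|\le U\ \forall i\}}\frac{|\{g\}|}{|g_1\cdots g_n|}\,|\omega_s|\le Q^nD^N(1+2Q\log_qU)^n.$$

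*Proof.* The tuple $(|g_i|)_i$ takes at most $(1+2Q\log_qU)^n$ values on the domain. Fix one of them. After multiplying the $g_i$ by constants in $F^{1/Q}$, we may assume it is $(1,\dots,1)$.

Let $\pi_F$ be a uniformiser of $F$, and write
$$g_i=\sum_{0\le e<Q}\pi_F^{e/Q}g_{i,e},\qquad g_{i,e}\in F[x].$$
At an $F$-point, the nonzero summands have distinct valuations modulo $\mathbb Z$. So $|g_i|=1$ forces $|g_{i,e}|\le1$ for all $e$. By multilinearity, $|\{g\}|\le\sum_G|\{G\}|$, where $G$ runs over the $Q^n$ tuples $(g_{1,e_1},\dots,g_{n,e_n})$.

For each $G$, the change of variables formula gives
$$\int_{Z_s(F)\cap\{\|G\|\le1\}}|\{G\}|\,|\omega_s|=\int_{\mathcal O_F^n}\#\{x\in F^N:f(s,x)=0,\ G(x)=w,\ \{G\}(x)\ne0\}\,dw.$$
By Bézout's theorem the integrand on the right is at most $D^N$. ∎

### 4.2. Condition 2 implies condition 3

By §2.1 we may work with a standard family as in §3. Let $\mathcal B$ be the $R$-algebra defined by the equations of $S$. Put $\mathcal A=\mathcal B[x]/(f)$ and $\mathcal P=\mathcal B^{\mathrm{perf}}[x]$. Fix finitely many ring generators of $\mathcal A$.

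Consider the multiplicative ultrametric seminorms $v$ on $\mathcal A$, with the topology of pointwise convergence. Let $\operatorname{ht}(v)$ be the maximum of $1$ and the values of $v$ on the generators. Put
$$T=\max(\operatorname{ht},\,J^{-1},\,|\mathfrak a|^{-1}).$$
By Tychonoff's theorem, $\mathcal K=\{v:T(v)=2\}$ is compact.

Each $v$ comes from a homomorphism of $\mathcal A$ to an algebraically closed valued field $\Lambda$. So $|g|_v$ is defined for $g\in\mathcal P$. It is continuous in $v$, because some $g^Q$ comes from $\mathcal B[x]$.

Fix $\epsilon>0$. We claim that for each $v\in\mathcal K$ there are $g\in\mathcal P^n$, $r\in R\setminus\{0\}$ and $a>0$ such that, at $v$,
$$|r\,g_1\cdots g_n|<\operatorname{ht}^a\,T^\epsilon\,|\mathfrak a|^\delta\,|\{g\}|,\qquad T^{-a}<|g_i|<T^a.\tag{4}$$

Call $g$ a *coordinate tuple* if each entry has the form $x_j$ or $x_j+1$. Since $J(v)\ne0$, some coordinate tuple has $|g_1\cdots g_n\{g\}|_v\ne0$. There are three cases.

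* If $\operatorname{ht}(v)>1$, use this tuple, with $r=1$ and $a$ large.
* If $|r_0|_v<1$ for some nonzero $r_0\in R$, use this tuple, with $r$ a high power of $r_0$ and $a$ large.
* Otherwise $k_0$ embeds in $\Lambda$ as a trivially valued field, and $v$ comes from a point of $Z(\Lambda^\circ)$ with $\min(J,|\mathfrak a|)=1/2$. Apply Proposition 3.3 with $\nu'=2^\epsilon|\mathfrak a|^\delta$. Its conclusion is unchanged when the $g_i$ are multiplied by elements of $L^\times$. So we can clear denominators and lift $g$ to $\mathcal P^n$. Take $r=1$ and $a$ large.

This proves the claim.

The conditions (4) are open. By compactness, a finite list of pairs $(g,r)$ and a single $a$ suffice for all of $\mathcal K$. The conditions are also invariant under replacing $v$ by a positive real power of $v$. So the same list works whenever $1<T(v)<\infty$.

If $T(v)=1$, then $J=|\mathfrak a|=1$, and some coordinate tuple has $|g_i|=|\{g\}|=1$. Add all coordinate tuples to the list, with $r=1$. Now every $v$ with $T(v)<\infty$ satisfies the non-strict form of (4) for some member of the list.

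Apply this to the seminorm of a point $z\in Z(F)$ with $\|z\|\le H$ and $J(z),|\mathfrak a(z)|\ge\sigma$. For a suitable constant $a_1$ we have
$$\operatorname{ht}\le H^{a_1},\qquad |r|\ge H^{-a_1},\qquad T\le T_0:=H^{a_1}/\sigma.$$
So some $g$ in the list satisfies, at $z$,
$$|\mathfrak a|^{-\delta}\le H^{a_1(a+1)}\,T_0^\epsilon\,\frac{|\{g\}|}{|g_1\cdots g_n|},\qquad T_0^{-a}\le|g_i|\le T_0^a.$$

At $s\in S(F)$, the listed tuples specialise to polynomials over $F^{1/Q}$. Both $Q$ and the degrees are bounded independently of $F$ and $s$. Summing Lemma 4.1 over the list bounds the fibre integral by
$$CH^{a_1(a+1)}T_0^\epsilon(1+\log_2T_0)^n\le C'H^{a'}\sigma^{-2\epsilon}.$$
As $\epsilon$ was arbitrary, condition 3 follows.

### 4.3. Condition 3 implies condition 1

Fix $E$ and $y$. Choose a smooth affine birational model $X'\to X_\Bbbk$ of the relevant component, on which $E=\{u=0\}$ is a nonempty smooth divisor. After shrinking $X'$, we may assume that:

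* $X'\setminus E\to X_\Bbbk$ is an open immersion;
* the ideals $\mathfrak m_y,\mathfrak a,\mathfrak j$ pull back to $(u^m),(u^j),(u^e)$.

If $d=0$, ignore $\mathfrak m_y$ and set $m=0$. Choose $F$ over which these data are defined and $E$ has a point.

In a small compact open neighbourhood of this point, let $U_\zeta=\{|u|=\zeta\}$, for small $\zeta\in|F^\times|$. These sets embed in one fixed ball $B(H)$. As $\zeta\to0$,
$$|\omega_X|(U_\zeta)\asymp\zeta^{A(E)},\qquad|\omega_Y|(\gamma(U_\zeta))=O(\zeta^{dm}),\tag{5}$$
and on $U_\zeta$ we have $|\mathfrak a|\asymp\zeta^j$ and $|\mathfrak j|\asymp\zeta^e$.

Integrating condition 3 over $\gamma(U_\zeta)$ gives
$$\zeta^{A(E)-\delta j}=O\bigl(\zeta^{dm-\epsilon\max(j,e)}\bigr).$$
Let $\zeta\to0$ and then $\epsilon\to0$. We obtain $A(E)\ge dm+\delta j$.

### 4.4. Condition 1 implies condition 2

Consider the cylinder of arcs of $X$ along which $\mathfrak m_y$ has order at least $m$ and $\mathfrak a$ has order at least $j$. A component can dominate a component of $X$ only if $d=j=0$, and then (2) is trivial. Otherwise Fact 2.1 and condition 1 show that each component has codimension at least $dm+\delta j$. Since $\dim\mathcal L_mX=m(n+d)$, this is (2). ∎

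## 5. Proof of Theorem C

(a) Apply Theorem B with $Y$ a point and $s<\delta\le\operatorname{lct}(\mathfrak a)$. For $j\ge1$, the set $\{|\mathfrak a|=q^{-j}\}$ contributes at most $CH^aq^{-j(\delta-s-\epsilon)}$. The set $\{|\mathfrak a|\ge1\}$ contributes at most $CH^a$, because $|\mathfrak a|\le H^a$ on $B(H)$. Take $\epsilon<\delta-s$ and sum, using $q\ge2$.

If $s>\operatorname{lct}(\mathfrak a)$, choose $E$ with $A(E)<s\operatorname{ord}_E\mathfrak a$. By (5), the integrals over the sets $U_\zeta$ are unbounded.

(b) Assume the jet condition. Write $\rho_H=\sum_{j\ge0}\rho^{(j)}$, where $\rho^{(0)}$ comes from $\{|\mathfrak j|\ge1\}$ and $\rho^{(j)}$ comes from $\{|\mathfrak j|=q^{-j}\}$ for $j\geq 1$.

Theorem B with $\mathfrak a=(1)$ and $\delta=0$ gives $\|\rho^{(j)}\|_\infty\le CH^aq^{\epsilon j}$. Part (a) and (3) give $\|\rho^{(j)}\|_1\le CH^aq^{-sj}$ for some $s>0$. Hence
$$\|\rho^{(j)}\|_r\le CH^aq^{j(\epsilon(r-1)-s)/r}.$$
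For small $\epsilon$ this is summable, uniformly in $q$.

Conversely, suppose that all $\rho_H$ lie in all $L^r$. Hölder's inequality and (5) give $\zeta^{A(E)}=O(\zeta^{dm(1-1/r)})$. Thus $A(E)\ge dm$, and §4.4 gives the jet condition. ∎

## 6. Conditions (R) and (F)

**Lemma 6.1.** *Let $\gamma$ be flat, let $Z=X_y$, and let $\eta:\widetilde Z\to Z$ be as in (R). If $0\le\delta\le\operatorname{lct}(\mathfrak j\mathcal O_{\widetilde Z})$, then (2) holds for $Z$ with $\mathfrak a=\mathfrak j$.*

*Proof.* We may assume $Z=\{f_1=\dots=f_c=0\}\subset\mathbb A^{N}$, with $N=n+c$. Choose a function $w$, nonzero on each component of $Z$, such that $\eta$ is an isomorphism over $\{w\ne0\}$.

Let $W$ be a component of the set in (2). It is closed and stable under $\pi\mapsto\lambda\pi$, so it contains a constant jet $x_0$. Take an arc through $x_0$ along which $w$ is not identically zero, and substitute $\pi^m$ for $\pi$. The resulting arc lies over $W$. Along it, both $w$ and $\mathfrak j$ have finite order, say at most $e_0$.

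Fix $M>m+3e_0$. The preimage of $W$ in $\mathcal L_MZ$ is cut out of $W\times\mathbb A^{N(M-m)}$ by $c(M-m)$ equations. So each of its components has dimension at least $\dim W+n(M-m)$. Its open subset where $w$ and $\mathfrak j$ have order at most $e_0$ is nonempty. It therefore suffices to show, for $j\le e\le e_0$, that
$$V_e=\{x\in\mathcal L_MZ:\operatorname{ord}_x\mathfrak j=e,\ \operatorname{ord}_xw\le e_0\}$$
has dimension at most $Mn-\delta e$.

Put $M'=M-e$, so that $M'>2e_0$. The fibre of $V_e\to\mathcal L_{M'}Z$ through $x$ consists of the jets $x+\pi^{M'}v$ with $f'(x)v\equiv0\bmod\pi^e$. By the Smith normal form it has dimension $(n+1)e$.

By Hensel's lemma, each $x\in V_e$ agrees modulo $\pi^{M'}$ with an arc of $Z$. Along this arc $w\neq0$, so the arc lifts to $\widetilde Z$ by properness. Thus the image of $V_e$ in $\mathcal L_{M'}Z$ lies in the image of
$$\widetilde V=\{\tilde x\in\mathcal L_{M'}\widetilde Z:\operatorname{ord}_{\tilde x}\mathfrak j=e\}.$$
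By Fact 2.1, $\dim\widetilde V\le M'n-\delta e$.

Each form $dx_{i_1}\wedge\dots\wedge dx_{i_n}$ lies in $\mathfrak j\,\omega_y$, and $\eta^*\omega_y$ is regular. So the $n\times n$ minors of $d\eta$ have order at least $e$ at every $\tilde x\in\widetilde V$. Hence the kernel of $d\eta(\tilde x)$ modulo $\pi^e$ has dimension at least $e$. For $v$ in this kernel, the jet $\tilde x+\pi^{M'-e}v$, taken in étale coordinates, has the same image as $\tilde x$. So the image of $\widetilde V$ has dimension at most $M'n-\delta e-e$. Altogether,
$$\dim V_e\le M'n-\delta e-e+(n+1)e=Mn-\delta e.\qquad∎$$

**Proposition 6.2.** *Under the hypotheses of Theorem A, the conditions of Theorem B hold with $\mathfrak a=\mathfrak j$ and some $\delta>0$.*

*Proof under (R).* By Lemma 6.1 and (3), it suffices to find one $Q$ such that every fibre has a resolution as in (R) with $\mathfrak j\mathcal O_{\widetilde Z}\not\subset\mathfrak m_x^{[Q]}$ at all closed points $x$.

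Descend the data to $X_0\to Y_0$ over a finitely generated field $k_0\subset k$. Let $Y'\subset Y_0$ be an integral closed subscheme. Since $\Bbbk$ has infinite transcendence degree over $k_0$, some $y\in Y(\Bbbk)$ lies over the generic point of $Y'$. Choose a resolution of $X_y$ as in (R), and a $Q$ that works for it.

Spread this resolution out over an integral $k_0$-scheme $Y''$ of finite type that dominates $Y'$. After shrinking $Y''$, it is a resolution as in (R) on every geometric fibre. The condition on $Q$ also spreads out: it says that finitely many Hasse derivatives generate the unit ideal on each of finitely many charts.

The image of $Y''$ contains a dense open subset of $Y'$, and this $Q$ works for all $\Bbbk$-points of that subset. Noetherian induction finishes the proof.

*Proof under (F).* Let $x\in X(\Bbbk)$, and let $t_1,\dots,t_d$ be étale coordinates on $Y_\Bbbk$ vanishing at $y=\gamma(x)$. By flatness they form a regular sequence in $\mathcal O_{X,x}$. The quotient $\mathcal O_{X_y,x}$ is Gorenstein, F-finite and F-rational, so it is a strongly F-regular domain [17]. In particular the fibre is generically smooth, and some $\Delta\in\mathfrak j$ has nonzero image in $\mathcal O_{X_y,x}$.

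For a strongly F-regular complete intersection and any such $\Delta$, the Fedder–Glassbrenner criterion [18] gives a $Q>1$ with
$$\Delta\,(t_1\cdots t_d)^{Q-1}\notin\mathfrak m_x^{[Q]}.$$
For $x'$ near $x$, put $G_{x'}=\Delta\prod_i\bigl(t_i-t_i(\gamma(x'))\bigr)^{Q-1}$. The Hasse derivatives of $G_{x'}$, evaluated at $x'$, are regular functions of $x'$. So $G_{x'}\notin\mathfrak m_{x'}^{[Q]}$ on a neighbourhood of $x$.

Cover $X_\Bbbk$ by finitely many such neighbourhoods, and let $\delta$ be the least of the numbers $1/(Q-1)$. Given $E$, choose a closed point $x'$ of its centre. Fact 2.2 gives
$$A(E)\ge d\operatorname{ord}_E(\mathfrak m_{\gamma(x')}\mathcal O_X)+\delta\operatorname{ord}_E\mathfrak j.$$
For $y\ne\gamma(x')$ we have $\operatorname{ord}_E(\mathfrak m_y\mathcal O_X)=0$. So condition 1 holds. ∎

## 7. Proofs of Theorem A and its corollaries

The following consequence of Hensel's lemma is a version of the local constancy theorem of [1], with polynomial bounds.

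**Lemma 7.1.** *There is an $a$ such that, if $\psi$ is $H$-smooth and supported in $\{|\mathfrak j|\ge1/H\}$, then $\rho_\psi$ is $H^a$-smooth.*

*Proof.* By §2.1 we may work with a standard family. Split $\psi$ according to the first large minor, and replace $H$ by a power of $H$. We may then assume that $\Delta=\det(\partial f/\partial x'')$ satisfies $|\Delta|\ge1/H$ on the support. Then
$$\rho_\psi(s)=\int_{F^n}\ \sum_{x'':\,(s,x',x'')\in\operatorname{supp}\psi}\frac{\psi}{|\Delta|}(s,x',x'')\,dx'.$$

Let $(s,x',x'')$ lie in the support, and let $s'\in S(F)$. Put $G(w)=f(s',x',x''+w)$. There is a constant $b\ge1$ such that, whenever $\|s-s'\|<H^{-4b}$:

* the coefficients of $G$, the entries of $G'(0)^{-1}$, and the Lipschitz constant of $\Delta$ on the ball of radius $H$ are at most $H^b$;
* $\|G(0)\|\le H^b\|s-s'\|$.

So $w\mapsto w-G'(0)^{-1}G(w)$ is a contraction of the ball $\|w\|<H^{-2b}$, and $G$ has a unique zero $w$ there. Both $\psi$ and $|\Delta|$ take the same values at $(s',x',x''+w)$ as at $(s,x',x'')$.

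The construction is symmetric in $s$ and $s'$, so it matches the terms of the two sums bijectively. Hence $\rho_\psi(s)=\rho_\psi(s')$. The bound on the support is clear. ∎

**Proof of Theorem A.** Use Proposition 6.2 and condition 3 of Theorem B, with $\epsilon=\delta/2$. In $X_y(F)\cap B(H)$, the set $\{|\mathfrak j|\ge1\}$ has volume at most $CH^a$. For $j\ge1$, the set $\{|\mathfrak j|=q^{-j}\}$ has volume at most $CH^aq^{-j\delta/2}$. Summing gives $\rho_H\le CH^a$, which implies the first assertion. It also gives
$$\int_{X_y(F)\cap B(H)\cap\{|\mathfrak j|<\sigma\}}|\omega_y|\le CH^a\sigma^{\delta/2}\qquad(0<\sigma\le1).\tag{6}$$

The function $\psi_\sigma=\psi\,1_{|\mathfrak j|\ge\sigma}$ is $(H/\sigma)^a$-smooth. By Lemma 7.1, $\rho_{\psi_\sigma}$ is $(H/\sigma)^{a_1}$-smooth for some constant $a_1\ge1$.

Given $y\ne y'$, put $\sigma=H(2\|y-y'\|)^{1/a_1}$. If $\sigma\le1$, then $\rho_{\psi_\sigma}(y)=\rho_{\psi_\sigma}(y')$, and (6) gives
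$$|\rho_\psi(y)-\rho_\psi(y')|\le2CH^a\sigma^{\delta/2}.$$
If $\sigma>1$, the same inequality follows from the first assertion. So the theorem holds with $\kappa=\delta/(2a_1)$. ∎

**Proof of Corollary 1.** By definition, $\mu_m^{X,e}$ is a finite sum of measures $1_{B(H)}|\omega_U|$ over affine charts $U$, with $H=\ell^{em}$. Cover each $U$ by finitely many connected principal open sets, each mapping into a chart of $Y$. By §2.1, their balls of radius $H^a$ cover $B(H)$. These balls map into balls of radius $H^{a'}$ in the charts of $Y$. Apply the bound $\rho_H\le CH^a$ to each piece and sum. ∎

**Proof of Corollary 2.** Take $k$ to be the given local field. A smooth compactly supported measure is a finite linear combination of measures $\psi|\omega_X|$ on affine charts as in §1.2, with $\psi$ being $H$-smooth for some $H$. So Theorem A under (R) shows that geo-FRS implies an-FRS in positive characteristic. The characteristic zero case was already known; see [2, §1.3.1].

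It remains to check, over $\Bbbk$, that the listed maps are flat, have smooth targets and satisfy (R).

First let $G$ be semisimple and simply connected. By Steinberg [20, §§6, 8], the map $\chi:G\to G/\!/G\cong\mathbb A^{\operatorname{rk}G}$ is flat, and each fibre is normal and contains a dense conjugacy class. Let $B=TU$ be a Borel subgroup and $h\in T$. The Grothendieck–Springer map
$$\eta:G\times^BhU\to\chi^{-1}(\chi(h))$$
is a resolution in every characteristic [21, §6], [22, §4.4]. Every fibre arises in this way.

The characters of $B$ on $\det\operatorname{Lie}U$ and on $\det(\operatorname{Lie}G/\operatorname{Lie}B)$ are inverse to each other. So $G\times^BhU$ has a nowhere vanishing $G$-invariant top form. The pull-back of the Gelfand–Leray form is also $G$-invariant. There is a dense orbit, so the two forms are proportional. This proves (R).

Next let $G$ be reductive with simply connected derived group $G'$, and let $Z^\circ$ be its maximal central torus. After the faithfully flat base change $Z^\circ\to G/G'$, the map $\chi_G$ becomes $\chi_{G'}\times\mathrm{id}_{Z^\circ}$. Hence $G/\!/G$ is smooth, and $\chi_G$ is flat with the same geometric fibres as $\chi_{G'}$.

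Finally, adding a suitable scalar matrix identifies the Chevalley map of $\mathfrak{gl}_n$, near any given fibre, with that of $\mathrm{GL}_n$. The unitary Chevalley maps become that of $\mathfrak{gl}_n$ over $\Bbbk$. ∎
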